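\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\T{\mathbb{T}}
\newcommand\m{\mathfrak{m}}
\newcommand\cA{\mathcal{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\Zbar{\overline{\Z}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\GSp{GSp}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Sz{Sz}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\diag{diag}

\title{A number field with Galois group $\Sz(32)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

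\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the Suzuki group $\Sz(32)$, the simple group of order $32\,537\,600$,
is the Galois group of an extension of $\Q$ unramified outside $2$ and $7$. The field is cut out by a
mod $2$ Galois representation that we find in the cohomology of the Siegel modular threefold of level $7$.
No computer calculation is involved.
\end{abstract}

\section{Introduction}
The inverse Galois problem over $\Q$ has been slow to yield even for small simple groups; see Zywina's
note \cite{Zy}. Several missing groups of order below $10^8$ were realised recently: $M_{23}$ in \cite{HJ},
the Suzuki group $\Sz(8)$ by Biallas (see \cite[\S1]{Sh3}), and $U_3(4)$, $L_3(8)$, $U_3(8)$ and $U_3(9)$ by Shaska
\cite{Sh1,Sh2,Sh3}. The next Suzuki group is $\Sz(32)$, of order $2^{10}\cdot5^2\cdot31\cdot41$, which is also below $10^8$.
We know of no earlier realisation of it over $\Q$.

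\begin{theorem}\label{main}
There is a Galois extension $L/\Q$ with $\Gal(L/\Q)\cong\Sz(32)$ that is unramified at every prime other than $2$ and $7$.
The ramification index of $7$ in $L$ is $25$.
\end{theorem}

\noindent
The proof gives neither a defining polynomial for $L$ nor a regular extension of $\Q(t)$.

Khare, Larsen and Savin \cite{KLS}, following Wiese \cite{Wi}, used automorphic forms that are supercuspidal at an auxiliary
prime to realise symplectic groups over finite fields of uncontrolled size. In that setting Suzuki groups have appeared as
images to be excluded \cite{DZ}. To obtain one, we need a representation fixed by an odd power of the
exceptional isogeny of $\Sp_4$, a map that exists only in characteristic $2$. We make this isogeny act on a set of automorphic
mod $2$ representations by combining two transfers. One is the Smith theory of Treumann and Venkatesh \cite{TV}, who already
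noticed exceptional isogenies in their correspondence. It goes from $\Sp_4$ to $\GL_4$, and we use it in a form that keeps track of
multiplicities. The other is the descent from $\GL_4$ to $\GSp_4$. At level $7$ the set has just five elements, and this
determines the field $\F_{32}$. The last step is similar in spirit to \cite{Sh3}, where duality and a simple Hecke eigenvalue force a unitary image.

Section~\ref{secconstr} describes the representation and states its key property, Proposition~\ref{key}.
In Section~\ref{secgroup} we deduce Theorem~\ref{main}, and in Section~\ref{secfixed} we prove the proposition.

\section{Construction of the representation}\label{secconstr}
Fix an isomorphism $\C\cong\Qbar_2$. Let $\m$ be the maximal ideal of $\Zbar_2$ and let $k=\overline\F_2$ be the residue field.
The letter $p$ always denotes a prime other than $2$ and $7$; note that $\sqrt p\equiv1\bmod\m$.
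Let $J$ be the antidiagonal $4\times4$ matrix with $J_{i,5-i}=(-1)^{i+1}$, and put
$$
G=\GL_4,\qquad \sigma(g)=J\,{}^t\!g^{-1}J^{-1},\qquad H=G^\sigma=\Sp_4 .
$$

The exceptional isogeny $\theta$ is a bijective endomorphism of $\Sp_4(k)$ such that $\theta^2$ squares all matrix entries and
$$
\theta\big(\diag(x,y,y^{-1},x^{-1})\big)=\diag(xy,\,x/y,\,y/x,\,1/xy).
$$
The group of fixed points of $\theta^5$ is $\Sz(32)$; see \cite[\S11]{St}.
Call a polynomial $z^4+az^3+bz^2+az+1\in k[z]$ \emph{reciprocal}. Its roots have the form $x^{\pm1},y^{\pm1}$, with
$a=x+x^{-1}+y+y^{-1}$ and $b=(x+x^{-1})(y+y^{-1})$, and they are distinct if and only if $ab\neq0$.
On characteristic polynomials $\theta$ induces the bijection $(a,b)\mapsto(b,a^2)$, which we also denote by $\theta$.
A \emph{system} is a family $P=(P_p)_p$ of reciprocal polynomials. It is \emph{regular} if some $P_p$ has distinct roots.
Thus $\theta$ permutes the systems and preserves regularity.

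\medskip\noindent
Choose a torus $T\cong\F_{7^4}^\times$ in $G(\F_7)$ such that $S=T\cap H(\F_7)$ is its subgroup of order $50$.
Throughout, $\chi$ is a character of $T$ of order $25$. Its restriction to $S$ has order $25$ as well, and every character of $S$ of order $25$ arises in this way.
Deligne--Lusztig induction \cite{DL} gives irreducible cuspidal representations
$$
\Pi_\chi=-R_T^G(\chi)\ \text{ of } G(\F_7),\qquad \tau_\chi=R_S^H(\chi|_S)\ \text{ of } H(\F_7),
$$
with $\dim\tau_\chi=(7^2-1)^2=2304$. They are self-dual and depend only on the orbit $\{\chi^{\pm1},\chi^{\pm7}\}$.
There are five such orbits.

Let $\cA_\chi$ be the set of cuspidal automorphic representations $\pi$ of $\GL_4(\A_\Q)$ that are self-dual,
cohomological for the trivial coefficient system and unramified outside $7$, and such that $\pi_7|_{\GL_4(\Z_7)}$ contains $\Pi_\chi$.
Let $\cA$ be the union of the $\cA_\chi$. For $\pi\in\cA$ the component $\pi_7$ is supercuspidal, so the following theorem,
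which rests on work of Kottwitz, Clozel and Harris--Taylor, applies.

\begin{theorem}[{\cite[\S4.3]{CHT}, \cite{TY}}]
Let $\pi$ be a self-dual regular algebraic cuspidal representation of $\GL_4(\A_\Q)$ with a supercuspidal component.
There is a continuous representation $r_\pi:\Gal(\Qbar/\Q)\to\GL_4(\Qbar_2)$ whose Frobenius-semisimple Weil--Deligne representation at each
prime $v\ne2$ is the Langlands parameter of $\pi_v\otimes|\det|^{-3/2}$.
\end{theorem}

\noindent
For $\pi\in\cA$ let $\rho_\pi:\Gal(\Qbar/\Q)\to\GL_4(k)$ be the semisimplified reduction of $r_\pi$. It is unramified outside $2$ and $7$.
The characteristic polynomial of $\rho_\pi(\Frob_p)$ is the reduction of that of the Satake parameter of $\pi_p$.
It is reciprocal because $\pi$ is self-dual. We write $P(\pi)$ for the system formed by these polynomials.

\begin{lemma}\label{local}
Let $\pi\in\cA$. Then $\rho_\pi$ is irreducible and the image of inertia at $7$ is cyclic of order $25$.
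The system $P(\pi)$ is regular, and $\theta^nP(\pi)=P(\pi)$ implies $5\mid n$.
\end{lemma}

\begin{proof}
Say $\pi\in\cA_\chi$. The parameter of $\pi_7$ is induced from a character of the unramified quartic extension of $\Q_7$ which on units is inflated
from $\chi$; see \cite{BH}. So inertia acts through a cyclic group of order $25$, and a generator has eigenvalues $\zeta^{\pm1},\zeta^{\pm7}$
with $\zeta$ of order $25$. These stay distinct modulo $\m$, and a Frobenius element at $7$ permutes the four eigenlines cyclically.
Hence $\rho_\pi$ is irreducible. By Chebotarev's theorem some $P(\pi)_p$ has roots $\zeta^{\pm1},\zeta^{\pm7}$, so $P(\pi)$ is regular.
If $\theta^n$ fixes $P(\pi)$, then so does $\theta^{2n}$, and therefore raising to the power $2^n$ permutes these roots.
As $2$ has order $20$ modulo $25$ and $2^5\equiv7$, this means that $5\mid n$.
\end{proof}

\begin{proposition}\label{key}
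The set $\cA$ is not empty, and $\theta^5P(\pi)=P(\pi)$ for every $\pi\in\cA$.
\end{proposition}

\noindent
Granting this, we choose $\pi\in\cA$, put $\rho=\rho_\pi$, and let $L$ be the fixed field of the kernel of $\rho$.

\section{Verification of the Galois group}\label{secgroup}
The ramification of $L$ is as stated in Theorem~\ref{main}, so it remains to determine the image of $\rho$.

By the theorems of Chebotarev and Brauer--Nesbitt, $\rho$ is self-dual. Being irreducible, it preserves a nondegenerate bilinear form $B$ that is unique up to
a scalar. Then ${}^tB=cB$ with $c^2=1$, so $B$ is symmetric. The vectors $v$ with $B(v,v)=0$ form an invariant subspace of codimension at most $1$,
so $B$ is alternating. We may therefore assume that $\rho$ takes values in $\Sp_4(k)$.

By Proposition~\ref{key}, the representations $\theta^5\circ\rho$ and $\rho$ have the same characteristic polynomials at every $\Frob_p$.
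Hence $\theta^5\circ\rho=g\rho g^{-1}$ for some $g\in\GL_4(k)$. This $g$ preserves $B$ up to a scalar, so after scaling it lies in $\Sp_4(k)$.
The Lang--Steinberg theorem \cite[\S10]{St} gives $h\in\Sp_4(k)$ with $g=\theta^5(h)^{-1}h$. Then every value of $h\rho h^{-1}$ is fixed by $\theta^5$.
So $\Gal(L/\Q)$ is a subgroup of $\Sz(32)$, and it has an element of order $25$.

By Suzuki's classification \cite[Thm.~9]{Su}, a proper subgroup of $\Sz(32)$ lies in a group of order $2^{10}\cdot31$, $2\cdot31$ or $4\cdot41$,
or in a group $C_{25}\rtimes C_4$. Only the last case is possible here, so suppose that $\Gal(L/\Q)\subset C_{25}\rtimes C_4$.
Inertia at $7$ has image $C_{25}$, and a Frobenius element at $7$ acts on it by an automorphism of order $4$.
Thus $L$ contains a cyclic quartic field, unramified outside $2$, in which $7$ is inert. By the Kronecker--Weber theorem this field lies in $\Q(\zeta_{16})$.
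But $7^2\equiv1\bmod16$, a contradiction. Hence $\Gal(L/\Q)\cong\Sz(32)$.

\section{Why is $\rho$ fixed by $\theta^5$?}\label{secfixed}
Let $K$ be the kernel of $G(\widehat\Z)\to G(\F_7)$, put $K_\infty=\mathrm O(4)\R_{>0}$, and let $D=G(\R)/K_\infty$.
The involution $\sigma$ acts on $D$, and $D^\sigma$ is the Siegel half space of degree $2$. Consider the manifolds
$$
Y_G=G(\Q)\backslash\big(D\times G(\A_f)/K\big),\qquad Y_H=H(\Q)\backslash\big(D^\sigma\times H(\A_f)/K^\sigma\big).
$$
Both quotients are by free actions, since principal congruence subgroups of level $7$ are torsion-free. The space $Y_H$ is the quotient of $D^\sigma$ by the
principal congruence subgroup of level $7$ in $\Sp_4(\Z)$. Cohomology has coefficients in $\C\cong\Qbar_2$ unless stated otherwise.

Let $\T_G$ and $\T_H$ be the spherical Hecke algebras away from $2$ and $7$, with coefficients in $\Zbar_2$. The algebra $\T_H$ acts on
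$$
V^i_\chi=\Hom_{H(\F_7)}\big(\tau_\chi,H^i(Y_H)\big).
$$
Its eigenvalues are integral. A simultaneous eigenvector has Satake parameters in $\SO_5$, with eigenvalues $1,u_p^{\pm1},v_p^{\pm1}$, and we attach to it the
system $Q$ for which $Q_p$ has roots $u_p^{\pm1},v_p^{\pm1}\bmod\m$. Let $V^i_\chi(Q)$ be the sum of the generalised eigenspaces with system $Q$, and put
$$
m_\chi(Q)=\sum_i(-1)^i\dim V^i_\chi(Q).
$$

\begin{proposition}\label{four}
The following statements hold for all $\chi$.
\begin{itemize}
\item[(a)] We have $\sum_Qm_\chi(Q)=-4$.
\item[(b)] If $Q$ is regular and $i\neq3$, then $V^i_\chi(Q)=0$.
\item[(c)] For every system $P$, the integer $m_\chi(\theta^2P)$ is divisible by $4$. It is zero unless $P=P(\pi)$ for some $\pi\in\cA_\chi$.
\item[(d)] For every $\pi\in\cA_\chi$ there is a character $\chi'$ of $T$ of order $25$ with $V^3_{\chi'}(\theta P(\pi))\neq0$.
\end{itemize}
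\end{proposition}

\begin{proof}[Proof of Proposition~\ref{key} from Proposition~\ref{four}]
Put $\mathcal R=\{P(\pi):\pi\in\cA\}$. By (c), a system $Q$ with $m_\chi(Q)\neq0$ lies in $\theta^2\mathcal R$, so it is regular by Lemma~\ref{local}.
For regular $Q$ we have $m_\chi(Q)=-\dim V^3_\chi(Q)$ by (b). So every nonzero term in (a) is a negative multiple of $4$, and there is exactly one such term.
Call its system $Q_\chi$. Then $Q_\chi\in\theta^2\mathcal R$, and $Q_\chi$ is the only regular system with $V^3_\chi(Q)\ne0$. Now (d) gives
$$
\theta\mathcal R\subset\{Q_\chi\}_\chi\subset\theta^2\mathcal R .
$$
The set in the middle is nonempty and has at most five elements. Since $\theta$ is a bijection, it follows that $1\le\#\mathcal R\le5$ and $\theta\mathcal R=\mathcal R$.
By Lemma~\ref{local} every orbit of $\theta$ on $\mathcal R$ has length divisible by $5$. So $\mathcal R$ is a single orbit of length $5$.
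\end{proof}

Two remarks will be used in the proof of Proposition~\ref{four}. First, let $M$ be the Shimura variety for $\GSp_4$ of principal level $7$.
It consists of six copies of $Y_H$, permuted by $\GSp_4(\F_7)$, and $\tau_\chi$ extends to that group.
Viewing $\T_H$ inside the Hecke algebra of $\GSp_4$, we obtain an isomorphism of $\T_H$-modules
\begin{equation}\label{six}
\Hom_{H(\F_7)}\big(\tau_\chi,H^i(M)\big)\cong(V^i_\chi)^{\oplus6}.
\end{equation}
If an unramified representation of $\GSp_4(\Q_p)$ has a Satake parameter with eigenvalues $\alpha_1,\dots,\alpha_4$, ordered so that
$\alpha_1\alpha_4=\alpha_2\alpha_3$, then $\T_H$ acts on its spherical vector with
\begin{equation}\label{uv}
u_p=\alpha_1/\alpha_3,\qquad v_p=\alpha_1/\alpha_2 .
\end{equation}

Second, the cohomology of $Y_G$ or $M$ is the direct sum of cuspidal cohomology and a part whose constituents are subquotients of
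properly parabolically induced representations \cite{Fr,FS}. The level $7$ invariants of such an induced representation are parabolically induced for the finite group.
So cuspidal representations of $G(\F_7)$ or $\GSp_4(\F_7)$ occur only in cuspidal cohomology.

\subsection{Verification of the Euler characteristic}
We prove (a). We have $\dim V^i_\chi=\dim H^i(\Sp_4(\Z),\tau_\chi)$. Brown's formula (\cite{Br}; see \cite{BHM} for this group) states that
$$
\sum_i(-1)^i\dim H^i(\Sp_4(\Z),\tau_\chi)=\sum_\gamma \mathrm{e}(C_\gamma)\,\tau_\chi(\gamma^{-1}).
$$
Here $\gamma$ runs over the conjugacy classes of elements of finite order, $C_\gamma$ is the centraliser, $\mathrm e$ is the orbifold Euler characteristic,
and we denote a representation and its character by the same symbol.

The order of $\gamma$ is prime to $7$, so its reduction is semisimple of the same order. The character $\tau_\chi$ vanishes on semisimple elements not conjugate
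into $S$, and $S$ is cyclic of order $50$. Hence only $\pm1$ and the elements with characteristic polynomial $\Phi_5$ or $\Phi_{10}$ contribute.
We have $\tau_\chi(-g)=\tau_\chi(g)$ because $\chi$ has odd order.

For $\gamma=\pm1$ we have $\mathrm e(\Sp_4(\Z))=\zeta(-1)\zeta(-3)=-1/1440$ by \cite{Ha}.
There are four classes with polynomial $\Phi_5$, each with centraliser of order $10$ (see \cite{SY}). Indeed, $\Z[\zeta_5]$ has class number one, so these classes correspond to the
invariant unimodular alternating forms on $\Z[\zeta_5]$ up to norms of units, that is, to the real units modulo squares. The centraliser is the group of units of relative norm one.
Modulo $7$ such a $\gamma$ is conjugate to a regular element $s\in S$ of order $5$. Since $\chi(s)\ne1$ and $7$ has order $4$ modulo $5$,
$$
\tau_\chi(\gamma)=\sum_{j=0}^3\chi(s^{7^j})=-1 .
$$
The classes with polynomial $\Phi_{10}$ are the negatives of these. The total is
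$$
2\cdot\frac{-2304}{1440}+8\cdot\frac{-1}{10}=-\frac{16}5-\frac45=-4 .
$$

\subsection{Verification of the degree}
We prove (b), using the kind of argument by which Weissauer \cite{We} studies the degrees other than $3$.
Suppose that $V^i_\chi(Q)\ne0$ with $i\ne3$. By (\ref{six}) and the second remark there is a unitary cuspidal representation $\Sigma$ of $\GSp_4(\A_\Q)$, unramified outside $7$,
whose finite part occurs in the interior cohomology $H^i_!(M)$ and whose Satake parameters give $Q$ through (\ref{uv}).

Fix $p$, and let $\alpha_1,\dots,\alpha_4$ be the eigenvalues of the Satake parameter of $\Sigma_p$. Identify $H^i_!(M)$ with $2$-adic \'etale cohomology.
It is pure of weight $i$ by Deligne's theorem. The congruence relation (\cite[Ch.~VII]{FC}; see also \cite{Le}) states that $\Frob_p$ is annihilated by the Hecke polynomial.
On the $\Sigma$-isotypic part the roots of that polynomial are the $p^{3/2}\alpha_j$, up to replacing $\Sigma$ by its dual according to conventions.
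Therefore $|\alpha_j|^2=p^{\pm(i-3)}\neq1$ for some $j$.

Since $\Sigma_p$ is unitary, $1/\overline{\alpha_j}=\alpha_j/|\alpha_j|^2$ is another eigenvalue $\alpha_{j'}$. So $\alpha_j/\alpha_{j'}$ is a power of $p$, and thus congruent to $1$ modulo $\m$.
By (\ref{uv}) this ratio is one of $u_p^{\pm1}$, $v_p^{\pm1}$, $(u_pv_p)^{\pm1}$, $(u_p/v_p)^{\pm1}$. In each case $Q_p$ has a repeated root.
This holds for all $p$, so $Q$ is not regular.

\subsection{Verification of the transfer to $\GL_4$}
We prove (c). The first step is a numerical form of the localisation argument of \cite{TV}. If an operator $t$ acts on a finite-dimensional $\Qbar_2$-vector space $W$, we write $W[t]$ for
the sum of the generalised eigenspaces whose eigenvalues are $2$-adic units.

\begin{lemma}\label{smith}
Let $t$ be a $\sigma$-invariant element of the Hecke algebra of $(G(\A_f),K)$ over $\Zbar_2$. Let $t'$ be an element of the Hecke algebra of $(H(\A_f),K^\sigma)$ over $\Zbar_2$
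that is congruent modulo $\m$ to the restriction of the function $t$. Then
$$
\sum_i(-1)^i\Tr\big(\sigma\mid H^i(Y_G)[t]\big)=\sum_i(-1)^i\dim H^i(Y_H)[t'] .
$$
\end{lemma}

\begin{proof}
For $R=\Q$ or $R=\Z_v$, a matrix $c\in G(R)$ satisfies $c\,\sigma(c)=1$ if and only if $cJ$ is skew-symmetric. Such a matrix $cJ$ is alternating, also when $v=2$, and all unimodular
alternating forms on $R^4$ are equivalent. So $H^1(\langle\sigma\rangle,G(R))$ is trivial. The factor of $K$ at $7$ is a pro-$7$ group, so $H^1(\langle\sigma\rangle,K)$ is trivial too.
It follows that $(G(\A_f)/K)^\sigma=H(\A_f)/K^\sigma$. It also follows that $(G(\Q)\backslash\Omega)^\sigma=H(\Q)\backslash\Omega^\sigma$ for any free $G(\Q)$-set $\Omega$ with a compatible
action of $\sigma$. The singular simplices of $Y_G$ are the $G(\Q)$-orbits $[\Delta,gK]$, with $\Delta$ a simplex of $D$. We conclude that the $\sigma$-fixed ones are exactly the simplices of $Y_H$.

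Let $\cO$ be the ring of integers of a finite extension of $\Q_2$ containing the values of $t$ and $t'$. Let $\varpi$ be a uniformiser and $\kappa$ the residue field.
For an $\cO[\sigma]$-module $N$ put
$$
\Br(N)=N^\sigma/\big((1+\sigma)N+\varpi N^\sigma\big).
$$
This additive functor sends a permutation module to the $\kappa$-vector space on the fixed basis elements. Hence it sends the singular chain complex $C_*(Y_G,\cO)$ to $C_*(Y_H,\kappa)$.
The operator $t$ acts on chains by
$$
[\Delta,gK]\longmapsto\sum_{hK}t(h)\,[\Delta,ghK],
$$
and commutes with $\sigma$. For a fixed simplex, the cosets $hK$ moved by $\sigma$ pair off and contribute an element of the image of $1+\sigma$. Thus $\Br(t)=t'$ on $C_*(Y_H,\kappa)$.

By the Borel--Serre compactification \cite{BS} and equivariant triangulation \cite{Il}, the space $Y_G$ has the equivariant homotopy type of a finite $\langle\sigma\rangle$-CW complex.
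So $C_*(Y_G,\cO)$ is homotopy equivalent over $\cO[\sigma]$ to a bounded complex $C$ of finitely generated permutation modules. Transport $t$ to an endomorphism of $C$.
Fitting's lemma gives $C=C'\oplus C''$, with $t$ invertible on $C'$ and topologically nilpotent on $C''$.
By the Krull--Schmidt theorem each $C'_n$ is a direct sum of copies of $\cO$ and $\cO[\sigma]$, and therefore
$$
\sum_n(-1)^n\Tr(\sigma\mid C'_n)=\sum_n(-1)^n\dim_\kappa\Br(C'_n).
$$
The left side is the left side of the lemma. The right side is the Euler characteristic of the part of $H_*(Y_H,\kappa)$ on which $t'$ is invertible.
The same Fitting decomposition, applied to $t'$ on a finite free complex equivalent to $C_*(Y_H,\cO)$, shows that this equals the right side of the lemma.
\end{proof}

\medskip\noindent
\textbf{The operator at $7$.}
Let $\eta$ run over the $32$ characters of $T$ of $2$-power order. The representations $\Pi_{\chi\eta}=-R_T^G(\chi\eta)$ are irreducible, cuspidal and distinct.
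Let $e$ be the sum of their central idempotents. Let $e'$ be the sum of the central idempotents of $\tau_\chi$ and of $R_S^H(\chi|_S\,\eta_0)$, where $\eta_0$ is the quadratic character of $S$.
Summing the character formula \cite[Thm.~4.2]{DL} over the twists kills the elements of even order and gives
$$
e=\frac1{7^6\cdot75}\sum_{\substack{g\in G(\F_7)\\ \text{of odd order}}}\Pi_\chi(g^{-1})\,g,\qquad
e'=\frac1{7^4\cdot25}\sum_{\substack{g\in H(\F_7)\\ \text{of odd order}}}\tau_\chi(g^{-1})\,g .
$$
Both have coefficients in $\Zbar_2$, and $e$ is $\sigma$-invariant because $\Pi_\chi$ is self-dual.

We claim that the restriction of $e$ to $H(\F_7)$ is congruent to $e'$. For this we must show that $\Pi_\chi(g)\equiv\tau_\chi(g)\bmod\m$ for $g\in H(\F_7)$ of odd order.
Both values vanish unless the semisimple part $s$ of $g$ is conjugate in $G(\F_7)$ to an element $s_0\in T$. In that case $s_0^{75}=1$.
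So $s^{25}$ is a symplectic scalar matrix of order dividing $3$, whence $s_0^{25}=1$.
If $s_0\ne1$, then $g=s$ is regular and conjugate to $s_0\in S$ in $H(\F_7)$, and
$$
\tau_\chi(g)=\sum_{j=0}^3\chi(s_0^{7^j})=-\Pi_\chi(g).
$$
If $s_0=1$, then $g$ is unipotent, and the values are as follows \cite{Gr,Sr}.
$$
\begin{array}{c|cccc}
\text{Jordan type of }g&(1^4)&(2,1^2)&(2^2)&(4)\\\hline
\Pi_\chi(g)&6\cdot48\cdot342&-6\cdot48&6&-1\\
\tau_\chi(g)&2304&-48&-6\text{ or }8&1
\end{array}
$$
The parities agree, which proves the claim.

Let $U\subset G$ be the upper unitriangular group. Fix a nontrivial character $\psi_0$ of $\F_7$ and put $\psi(u)=\psi_0(u_{12}+u_{23}+u_{34})$ for $u\in U(\F_7)$.
This character is $\sigma$-invariant. Its restriction $\psi_0(2u_{12}+u_{23})$ to $U^\sigma(\F_7)$ is nondegenerate.
Let $e_\psi$ and $e'_\psi$ be the idempotents of $\psi$ and of this restriction, and put $\varepsilon=ee_\psi$ and $\varepsilon'=e'e'_\psi$.
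Restriction to $H(\F_7)$ is multiplicative modulo $\m$ on $\sigma$-invariant elements of the group ring, as the other terms of a product cancel in pairs. Hence
\begin{equation}\label{idem}
\varepsilon|_{H(\F_7)}\equiv\varepsilon'\bmod\m .
\end{equation}
By \cite[Thm.~10.7]{DL}, applied to $\GL_4$ and $\GSp_4$, the idempotent $\varepsilon$ has rank one on each $\Pi_{\chi\eta}$, and $\varepsilon'$ has rank one on $\tau_\chi$.
The element $-1\in H(\F_7)$ acts trivially on $Y_H$ and by $-1$ on $R_S^H(\chi|_S\,\eta_0)$. Therefore $\varepsilon'H^i(Y_H)\cong V^i_\chi$ as $\T_H$-modules.

\medskip\noindent
\textbf{The operator away from $7$.}
Let $P$ be a system with roots $x_p^{\pm1},y_p^{\pm1}$. For $f\in\T_G$ let $f(P)\in k$ be the value of the Satake transform $\hat f$ at the matrices $\diag(x_p,y_p,y_p^{-1},x_p^{-1})$.
For $f\in\T_H$ define $f(P)$ in the same way, using the elements $\diag(x_p,y_p,1,y_p^{-1},x_p^{-1})$ of $\SO_5$. The following is a case of the computation in \cite[\S8]{TV}:
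\begin{equation}\label{satake}
f(P)=(f|_H)(\theta^2P)\qquad\text{for $\sigma$-invariant }f\in\T_G .
\end{equation}
Here is a direct proof. For a family $\mu=(\mu_p)$ of cocharacters of the diagonal torus, almost all trivial, put $d_\mu=(\mu_p(p))_p$. Since $\sqrt p\equiv1$, we have
$\hat f(\mu)\equiv\sum_uf(d_\mu u)$, where $u$ runs over the restricted product of the sets $U(\Q_p)/U(\Z_p)$. If $\mu$ is fixed by $\sigma$, then the cosets moved by $\sigma$ cancel in pairs.
The fixed cosets come from $U^\sigma$, because $U(\Z_p)$ is a pro-$p$ group. So $\hat f(\mu)$ is congruent to the Satake transform of $f|_H$ at $\mu$.
When we evaluate $\hat f$ at $P$, the terms for $\mu$ and $\sigma\mu$ are equal, so only the fixed $\mu$ survive. A fixed cocharacter $\mu_p=(m,n,-n,-m)$ takes the value
$(x_p^2)^m(y_p^2)^n$. As $\theta^2P$ has roots $x_p^{\pm2},y_p^{\pm2}$, this proves (\ref{satake}).

Now fix $P$. Let $E$ be the finite set consisting of the systems $\theta^{-2}Q$, with $Q$ occurring in $H^*(Y_H)$, and the systems given by the Satake parameters of the self-dual cuspidal representations contributing to $H^*(Y_G)$.
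By interpolation there is $f_0\in\T_G$ with value $1$ at $P$ and value $0$ at the other members of $E$. The operator $f=f_0\,\sigma(f_0)$ is $\sigma$-invariant and has the same values there,
since $\sigma(f_0)$ and $f_0$ agree at every system. By (\ref{idem}), Lemma~\ref{smith} applies to $t=\varepsilon f$ and $t'=\varepsilon'\,(f|_H)$. Using (\ref{satake}) we obtain
\begin{equation}\label{trace}
m_\chi(\theta^2P)=\sum_i(-1)^i\Tr\big(\sigma\mid H^i(Y_G)[t]\big).
\end{equation}

\medskip\noindent
\textbf{The trace.}
By the second remark and multiplicity one,
$$
\varepsilon H^i(Y_G)=\bigoplus_{\pi\text{ cuspidal}}H^i(\mathfrak{gl}_4,K_\infty;\pi_\infty)\otimes\varepsilon\pi_f^K .
$$
If $\pi$ contributes, then it is unramified outside $7$ and $\pi_7$ contains some $\Pi_{\chi\eta}$. So $\pi_7$ is compactly induced from an extension of $\Pi_{\chi\eta}$ to $\Q_7^\times\GL_4(\Z_7)$,
its level $7$ invariants are exactly $\Pi_{\chi\eta}$, and $\varepsilon\pi_f^K$ is a line.
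The component $\pi_\infty$ is the same for all contributing $\pi$; see \cite[\S3.5]{Cl}. Its parameter is $I_1\oplus I_3$, where $I_w$ is induced from the character $(z/|z|)^w$ of $\C^\times$.
It is isomorphic to its twist by the sign character. Its $(\mathfrak{gl}_4,K_\infty)$-cohomology has dimension one in degrees $4$ and $5$ and vanishes in all other degrees.

The involution $\sigma$ maps the summand of $\pi$ to that of its dual, so only self-dual $\pi$ contribute to (\ref{trace}). By the choice of $f$, the ones that do are those whose system is $P$.
Fix an involution $A_\infty$ of $\pi_\infty$ that intertwines $\pi_\infty$ with $\pi_\infty\circ\sigma$. Let $c$ be its alternating trace on the cohomology of $\pi_\infty$, so that $c\in\{0,2,-2\}$.
By Schur's lemma $\sigma$ acts on a self-dual $\pi$ as $A_\infty\otimes A_f$, with $A_f$ an involution that acts by a sign on the line $\varepsilon\pi_f^K$.
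So each such $\pi$ contributes $\pm c$.

If $\pi$ is self-dual, then so is $\Pi_{\chi\eta}$. Comparing odd parts gives $(\chi\eta)^{49}=(\chi\eta)^{-1}$, so $\eta^2=1$.
Let $\nu$ be the quadratic Dirichlet character modulo $7$. Twisting by $\nu$ interchanges the two possibilities for $\eta$ and changes neither $\pi_\infty$ nor the system.
Hence the representations that contribute to (\ref{trace}) come in pairs $\pi\not\cong\pi\otimes\nu$, one pair for each $\pi\in\cA_\chi$ with $P(\pi)=P$.
Each pair contributes $\pm c\pm c$, which is a multiple of $4$. This proves (c).

\subsection{Verification of the descent to $\GSp_4$}
We prove (d), with the help of the following known results.

\begin{theorem}[{\cite{GRS}, \cite[\S7]{CKPSS}, \cite[\S12]{GT}}]\label{descent}
Let $\pi$ be a self-dual cuspidal representation of $\GL_4(\A_\Q)$ with trivial central character. Then $\pi$ is the functorial lift of a globally generic cuspidal representation $\Sigma$
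of the split group $\SO_4$ or of the split group $\SO_5$, and the lift is compatible with Langlands parameters at infinity. In the second case, view $\Sigma$ as a representation of $\GSp_4(\A_\Q)$ with trivial
central character. Then at every finite place $v$ the parameter attached to $\Sigma_v$ by Gan and Takeda is, as a four-dimensional representation, the parameter of $\pi_v$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1]{Lu}; see also \cite{Sa}}]\label{lust}
For a tame regular discrete parameter of $\GSp_4$ over a finite extension of $\Q_v$, with $v$ prime, the packet of Gan and Takeda is the packet constructed by DeBacker and Reeder \cite{DR}.
\end{theorem}

Let $\pi\in\cA_\chi$. Its central character has order at most $2$ and is unramified outside $7$. It is also unramified at $7$, because $\chi$ is trivial on $\F_7^\times$. So it is trivial.
The representations $I_1$ and $I_3$ are irreducible, symplectic and not isomorphic, so $I_1\oplus I_3$ is not orthogonal. We are therefore in the second case of Theorem~\ref{descent}.
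We examine the local components of $\Sigma$.

At infinity the parameter is $I_1\oplus I_3$. So $\Sigma_\infty$ is a discrete series representation with the infinitesimal character of the trivial representation, and it has cohomology in degree $3$.

At a prime $v\ne7$ the parameter is unramified. Centralisers of semisimple elements of $\GSp_4(\C)$ are connected, so the packet has one element \cite[Main Theorem]{GT}.
Hence $\Sigma_v$ is unramified, with the same Satake parameter as $\pi_v$.

At $7$ the parameter is tame and irreducible. Inertia acts through a regular element of order $25$, and Frobenius permutes its eigenlines cyclically. The packet again has one element.
By Theorem~\ref{lust} and the construction in \cite[\S4]{DR}, the restriction of $\Sigma_7$ to $\GSp_4(\Z_7)$ contains the Deligne--Lusztig representation attached to a character $\tilde\chi$ of the
Coxeter torus $\tilde S\supset S$ of $\GSp_4(\F_7)$. The character $\tilde\chi$ corresponds to the action of inertia under the Langlands correspondence for tori, which is a group isomorphism. So $\tilde\chi$ has order $25$.
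Since $[\tilde S:S]=6$, its restriction to $S$ has order $25$ too. Thus $\Sigma_7|_{H(\Z_7)}$ contains $\tau_{\chi'}$ for some $\chi'$ of order $25$.

Cuspidal cohomology injects into the cohomology of $M$, so $\Sigma$ contributes an eigenvector to $\Hom_{H(\F_7)}(\tau_{\chi'},H^3(M))$.
If the Satake parameter of $\pi_p$ has eigenvalues $\alpha,\beta,\beta^{-1},\alpha^{-1}$, then (\ref{uv}) gives $u_p=\alpha\beta$ and $v_p=\alpha/\beta$.
The system of this eigenvector is therefore $\theta P(\pi)$, and (\ref{six}) shows that $V^3_{\chi'}(\theta P(\pi))\ne0$.
This completes the proof of Proposition~\ref{four}, and with it the proofs of Proposition~\ref{key} and Theorem~\ref{main}.

\end{document}
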